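\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\mr}{\mathfrak{r}}
\newcommand{\mn}{\mathfrak{n}}
\newcommand{\mc}{\mathfrak{c}}
\newcommand{\mj}{\mathfrak{j}}
\newcommand{\me}{\mathfrak{e}}
\newcommand{\Cone}{\textnormal{Cone}}

\begin{document}

\title{Asymptotic cones of Lie groups and rays of weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the asymptotic cones of a large class of connected Lie groups. For any connected Lie group, the bilipschitz type of a single cone determines a Carnot group and the half-lines spanned by the weights. When the weights lie in an open half-space, as for semisimple groups and homogeneous Hadamard manifolds, we obtain a complete algebraic classification, both topological and bilipschitz. The remaining invariant is the exponential radical, stripped of its scalars and of the brackets between proportional weights. The bilipschitz classification also holds when the exponential radical is abelian, and in a multiplicity-free case.
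\end{abstract}

\section{Introduction}

Fix an unbounded ultrafilter $\omega$ on the positive reals, and let $\Cone_\omega(G)$ be the corresponding asymptotic cone of a connected Lie group $G$. Cornulier \cite{C2} proposed to classify Lie groups by their cones, and carried out the first step. Call \emph{model} a triangulable group $G=R\rtimes H$ in which $R$ is the exponential radical and $H$ is a Carnot group acting $\R$-diagonalizably on the Lie algebra $\mr$ of $R$. By \cite[Corollary 1.3]{C2}, the cones of any connected Lie group are bilipschitz to those of a model. It remains to decide when two models have the same cone.

The answer is known in a few cases. For nilpotent groups it is Pansu's theorem \cite{Pa}. Negatively curved groups all have the same cone, a universal real tree \cite{DP}. For simple groups of higher rank the cone is a Euclidean building, whose topology determines the group, by work of Kleiner and Leeb \cite{KL} and of Kramer, Shelah, Tent and Thomas \cite{KT,KSTT}. For general solvable groups one has some invariants, such as the dimension \cite{C1} and information on the fundamental group \cite{C3,Ve}. The rigidity theorems for quasi-isometries of solvable groups \cite{EFW,Pe,OA} rest on volume counts, which are not available for a map given only between cones.

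Let $G$ be a model. Write $\mr=\bigoplus\mr_\alpha$, where the \emph{weights} $\alpha$ are homomorphisms $H\to\R$ and $h$ acts on $\mr_\alpha$ by $e^{\alpha(h)}$. The spaces $\mr_\alpha$ with $\alpha\neq0$ generate $\mr$. A \emph{ray} of $G$ is an open half-line $\rho\subset\mathrm{Hom}(H,\R)$ containing a weight, and we set $\mn_\rho=\bigoplus_{\alpha\in\rho}\mr_\alpha$. Primes always refer to a second model $G'$. A map $H\to H'$ \emph{matches the rays} if composition with it is a bijection from the rays of $G'$ to those of $G$. We then denote corresponding rays by the same letter.

\begin{thm}\label{A}
Let $G,G'$ be arbitrary models. If $\Cone_\omega(G)$ and $\Cone_\omega(G')$ are bilipschitz homeomorphic, then some Carnot isomorphism $H\to H'$ matches the rays.
\end{thm}

We say that two rays $\rho,\sigma$ \emph{commute} if $[\mn_\rho,\mn_\sigma]=0$. If opposite rays always commute, then $\mr=\bigoplus\mn_\rho$, and we define the \emph{cross product} on $\mr$ by
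$$x\times y=\sum_{\rho\neq\sigma}[x_\rho,y_\sigma].$$
Let $k\supset\R$ be the residue field of the Robinson field of $\omega$; it is real closed (see \S\ref{coord}). The \emph{cross ring} of $G$ is $(\mr\otimes k,+,\times)$, viewed as a nonassociative ring and not as a $k$-algebra. Isomorphisms of cross rings are required to map each $\mn_\rho\otimes k$ onto $\mn'_\rho\otimes k$.

We call $G$ \emph{pointed} if its weights lie in an open half-space. This holds for the models of semisimple groups and, by \cite{AW}, of all homogeneous Hadamard manifolds. We call $G$ \emph{thin} if opposite rays commute and every $\mn_\rho$ is one-dimensional. Here is our main result.

\begin{thm}\label{B}
Let $G,G'$ be models. The following condition implies that $\Cone_\omega(G)$ and $\Cone_\omega(G')$ are bilipschitz homeomorphic:
\begin{itemize}
\item[$(*)$] opposite rays commute in both groups, and there is a Carnot isomorphism $H\to H'$ matching the rays, for which the cross rings are isomorphic.
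\end{itemize}
It is also necessary in each of the following cases:
\begin{itemize}
\item[(a)] $G$ is pointed;
\item[(b)] any two distinct rays of $G$ commute (for instance, $R$ is abelian);
\item[(c)] $G$ and $G'$ are thin.
\end{itemize}
In case {\rm(c)}, the isomorphism of cross rings can be chosen to come from an isomorphism of real Lie algebras $\mr\to\mr'$.
\end{thm}

In (a) and (b) nothing is assumed about $G'$, so the theorem describes all connected Lie groups having the same cone as $G$. For pointed groups the topology alone suffices to recover the cross ring.

\begin{thm}\label{C}
Let $G,G'$ be pointed models. Then $\Cone_\omega(G)$ and $\Cone_\omega(G')$ are homeomorphic if and only if $\dim H=\dim H'$ and there is a linear isomorphism between the spans of the weights, matching the rays, for which the cross rings are isomorphic.
\end{thm}

Thus the cone of a pointed group forgets the brackets inside a ray and the field of scalars, and remembers the rest. Forgetting the scalars matters: Galois conjugate complex groups have bilipschitz cones (Example \ref{cr}).

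These results fall short of a classification for all connected Lie groups. Outside the cases (a), (b), (c), Theorem \ref{A} is the only general obstruction that we obtain. We do not address the quasi-isometry classification.

Several ideas are borrowed. The description of cones by valued fields follows \cite{KT,C3}. For abelian $R$, the insensitivity of the cone to the sizes of the weights goes back to the description by products of trees in \cite{C1}. Section \ref{diff} combines Pansu's differentiation theorem with averaging over a space of maps, in the manner of Shalom \cite{Sh}; it plays the role of the coarse differentiation of \cite{EFW}. Lemmas \ref{finite} and \ref{chambers} adapt the analysis of topological flats in buildings in \cite[Section 6]{KL}. Isomorphism of cross rings is a variant of P.~Hall's isoclinism.

\setcounter{tocdepth}{1}
\tableofcontents

\section{The cone of a model}

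\subsection{Coordinates}\label{coord}
The Robinson field $K$ consists of the real families $(\lambda_t)$ with $\log(1+|\lambda_t|)=O(t)$, modulo those on which
$$\|\lambda\|=\exp\lim_\omega t^{-1}\log|\lambda_t|$$
vanishes. It is a real closed ultrametric field, and $\|\cdot\|$ is trivial on $\R$. It is spherically complete, that is, every chain of balls has a common point \cite{Lu}. By Kaplansky's theorem \cite{Ka,TW}, we can identify $K$ with the Hahn field $k((T^\R))$, with $\R\subset k$ and $\|T^s\|=e^{-s}$.

For a real vector space $V$, we give $V_K=V\otimes K$ the sup norm in a real basis. We identify nilpotent Lie rings over $\Q$ with the groups defined by the Baker--Campbell--Hausdorff formula. For a field $F\supset\R$, write $P(F)$ and $N_\rho(F)$ for the groups $\mr\otimes F$ and $\mn_\rho\otimes F$, and put $P=P(K)$, $N_\rho=N_\rho(K)$. For $h\in H$ and $z\in P$, set
$$\ell_h(z)=\max\bigl(0,\ \max_\alpha(\log\|z_\alpha\|-\alpha(h))\bigr),\qquad P_h=\{z:\ell_h(z)=0\}.$$
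If $c$ is the nilpotency class of $\mr$, the ultrametric inequality gives, for every $n$,
\begin{equation}\label{ultra}
\ell_h(z_1\cdots z_n)\le c\max_i\ell_h(z_i).
\end{equation}
In particular $P_h$ is a subgroup. We choose a homomorphism in each ray $\rho$ and also denote it by $\rho$. Then $N_\rho\cap P_h$ depends only on $s=\rho(h)$; we call it $N_\rho^s$.

Give $H$ a Carnot metric $d_H$, with dilations $\delta_t$. The word length of $rh\in G$ is equivalent to $\log(1+|r|)+d_H(1,h)$, where $|\cdot|$ is a norm on $\mr$ \cite[Section 4]{C2}. Let $[x,h]$ be the point of $X=\Cone_\omega(G)$ defined by the family $x_t\,\delta_t(h)$, for $x=(x_t)\in P$ and $h\in H$. Every point has this form, and the length estimate gives
\begin{equation}\label{dist}
d([x,h],[y,h'])\asymp d_H(h,h')+\ell_h(x^{-1}y),
\end{equation}
where $\asymp$ is equality up to multiplicative constants. So $[x,h]=[y,h']$ exactly when $h=h'$ and $x^{-1}y\in P_h$. The solvable group $P\rtimes H$ acts transitively and isometrically on $X$ by left translations. We put $o=[1,1]$.

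\subsection{Sheets}
The projection $p:X\to H$ is Lipschitz. Its fibres are totally disconnected by \eqref{ultra}. Hence compact subsets of $X$ have dimension at most $\dim H$ \cite[Theorem VI.7]{HW}.

The \emph{sheet} of $x\in P$ is the bilipschitz section $h\mapsto[x,h]$ of $p$. The sheets of $x$ and $y$ coincide precisely over
\begin{equation}\label{meet}
\{h\in H:\ \alpha(h)\ge\log\|(x^{-1}y)_\alpha\|\text{ for all }\alpha\}.
\end{equation}
If $x^{-1}y$ is a nontrivial element of $N_\rho$, this is a half-space $\{\rho\ge s\}$.

\begin{lem}\label{section}
Every continuous section of $p$ is a sheet.
\end{lem}
\begin{proof}
We argue by induction on $c$. Let $\mathfrak z$ be the last nonzero term of the lower central series of $\mr$. Modulo $\mathfrak z$ the section is a sheet. After a translation it is therefore $h\mapsto[z(h),h]$ with $z(h)\in\mathfrak z_K$.

For a weight $\alpha$ of $\mathfrak z$, let $B_\alpha(h)$ be the closed ball of centre $z_\alpha(h)$ and radius $e^{\alpha(h)}$. If $\alpha(h_1)\le\alpha(h)$, join $h_1$ to $h$ by a path on which $\alpha\le\alpha(h)$. Subdividing it finely, and using \eqref{dist} and the ultrametric inequality, we get $z_\alpha(h_1)\in B_\alpha(h)$. So the balls $B_\alpha(h)$ form a chain and have a common point $z_\alpha$. The section is the sheet of $\sum z_\alpha$.
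\end{proof}

\subsection{The cross product}\label{cross}
Assume that opposite rays commute. For $\rho\ne\sigma$, the bracket $[\mn_\rho,\mn_\sigma]$ lies in the rays strictly between $\rho$ and $\sigma$. Let $\mj$ be the span of all these brackets, and let $\mc$ be the annihilator of the cross product. Both are graded by the weights. We write $\mj_\rho$ and $\mc_\rho$ for their intersections with $\mn_\rho$.

The space $\mj$ is an ideal. Indeed, let $u\in\mn_\rho$, $y\in\mn_\sigma$, $z\in\mn_\tau$ with $\sigma\neq\tau$. If $\rho$ is not strictly between $\sigma$ and $\tau$, then $[u,[y,z]]=u\times[y,z]$. If it is, the Jacobi identity gives
$$[u,[y,z]]=(u\times y)\times z+y\times(u\times z).$$
The quotient $\mr/\mj$ is the direct product of the Lie algebras $\mn_\rho/\mj_\rho$.

\section{Differentiation}\label{diff}

In this section $G$ and $G'$ are arbitrary models and $f:X\to X'$ is a bilipschitz homeomorphism.

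\subsection{Blowing up}
Fix a nonprincipal ultrafilter on the positive integers. Let $K_1$ be the field of sequences $(\lambda_j)$ in $K$ with $\|\lambda_j\|^j$ bounded, modulo those on which the absolute value $\lim\|\lambda_j\|^j$ vanishes. It is an ordered field containing $\R$, and it is spherically complete by the usual diagonal argument. The ultralimit $X_1$ of $(X,jd,o)$ is described by \eqref{dist} with $K_1$ in place of $K$: the sequence $[x_j,h_j]$ corresponds to $[(x_j),\lim\delta_jh_j]$. Lemma \ref{section} holds in $X_1$, with the same proof. In the next statement, $P_h$ and $P'_h$ are taken over $K_1$.

\begin{prop}\label{blow}
Let $\Gamma\subset P(K_1)$ be generated by countably many elements of the groups $N_\rho(K_1)$, including a nontrivial one for each $\rho$. There are a Carnot isomorphism $\varphi:H\to H'$ matching the rays and a map $\Phi:\Gamma\to P'(K_1)$, with $\Phi(1)=1$, such that for all $x,y\in\Gamma$ and $h\in H$,
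\begin{equation}\label{equiv}
x^{-1}y\in P_h\iff\Phi(x)^{-1}\Phi(y)\in P'_{\varphi(h)}.
\end{equation}
\end{prop}

This contains Theorem \ref{A}.

\begin{proof}
For $g\in P\rtimes H$, define $u_g:H\to H'$ by
$$u_g(h)=p'f(g\,o)^{-1}\cdot p'f(g\,[1,h]).$$
For a suitable $L$, all $u_g$ lie in the compact metrizable space $\mathcal U$ of $L$-Lipschitz maps $H\to H'$ sending $1$ to $1$. The group $H$ acts on $\mathcal U$ by $(u\cdot h)(y)=u(h)^{-1}u(hy)$, and $u_{gh}=u_g\cdot h$. Choose a right-invariant mean on the discrete amenable group $P\rtimes H$. Its image under $g\mapsto u_g$ defines an $H$-invariant probability measure $\mu$ on $\mathcal U$.

By Pansu's theorem \cite{Pa}, each $u\in\mathcal U$ is differentiable almost everywhere, the differential being a Carnot homomorphism. By invariance and Fubini's theorem, $\mu$-almost every $u$ is differentiable at $1$. Let $e_j(u)$ be the distance in $\mathcal U$ from $\delta_j\circ u\circ\delta_{1/j}$ to the set of Carnot homomorphisms. Then $\int e_j\,d\mu\to0$.

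Enumerate $\Gamma=\{\gamma_1,\gamma_2,\dots\}$, and represent $\gamma_i$ by a sequence $(\gamma_{i,j})_j$ in $P$. Choose $m_j\to\infty$ with $m_j\int e_j\,d\mu\to0$. By right invariance, the function $g\mapsto\sum_{i\le m_j}e_j(u_{g\gamma_{i,j}})$ has mean $m_j\int e_j\,d\mu$. So there are elements $g_j$ such that $e_j(u_{g_j\gamma_{i,j}})\to0$ for every $i$.

Compose $f\circ g_j$ with a translation of $X'$ so that it maps $o$ to $o'$, and let $f_1:X_1\to X_1'$ be the ultralimit. It is bilipschitz. For each $\gamma\in\Gamma$, the map $h\mapsto p'f_1[\gamma,h]$ is a left translate of a Carnot homomorphism. The sheets of $\gamma$ and $\gamma n$ agree over a half-space when $n\in N_\rho(K_1)$, so these maps all coincide. They equal a Carnot homomorphism $\varphi$.

The connected group $\ker\varphi$ is embedded by $h\mapsto f_1[1,h]$ in a fibre of $p'$, so it is trivial. Applying this to $f^{-1}$ as well, we get $\dim H=\dim H'$, and $\varphi$ is an isomorphism. By Lemma \ref{section}, $f_1[x,h]=[\Phi(x),\varphi(h)]$ for some map $\Phi$ on $\Gamma$. After a translation $\Phi(1)=1$. Injectivity of $f_1$ gives \eqref{equiv}.

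Let $n\in\Gamma\cap N_\rho(K_1)$ be nontrivial. The sheets of $1$ and $\Phi(n)$ agree exactly over the image of a half-space $\{\rho\ge s\}$. By \eqref{meet}, some weight $\alpha'$ satisfies $\alpha'\circ\varphi\in\rho$. So every ray of $G$ comes from a ray of $G'$. By symmetry the numbers of rays are equal, and $\varphi$ matches the rays.
\end{proof}

When $\mr'_0=0$, the last paragraph shows more: for $x\in\Gamma$ and $n\in\Gamma\cap N_\rho(K_1)^s$,
\begin{equation}\label{step}
\Phi(xn)\in\Phi(x)\,N'_\rho(K_1)^s.
\end{equation}

\subsection{Commuting rays}

\begin{proof}[Proof of Theorem \ref{B}, necessity in case {\rm(b)}]
Exchanging the groups, assume that distinct rays of $G'$ commute, so that $P'(K_1)=\prod N'_\tau(K_1)$. We show that distinct rays of $G$ commute.

Suppose $[\mn_\rho,\mn_\sigma]\ne0$ with $\rho\neq\sigma$. Take a nonzero iterated bracket $w$ of weight vectors from $\mn_\rho$ and $\mn_\sigma$, involving both rays, of maximal length. By maximality, the corresponding iterated group commutator equals $w$. This remains true after multiplying the entries by scalars. Fix $a\in K_1$ with $\|a\|>1$ and put $z=aw$. The sheets of $z$ and $1$ are distinct, even if $w$ has weight zero.

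Let $s$ be an integer. By moving scalars from one entry to another, we can write $z$ as a word in $N_\rho(K_1)^s\cup N_\sigma(K_1)$, and also as a word in $N_\rho(K_1)\cup N_\sigma(K_1)^s$. Apply Proposition \ref{blow} to a group $\Gamma$ containing the letters of all these words. By \eqref{step}, $\Phi(z)$ has components only in $\rho$ and $\sigma$, and they lie in $N'_\rho(K_1)^s$ and $N'_\sigma(K_1)^s$ for every $s$. So $\Phi(z)=1$, contradicting \eqref{equiv}.

Both cross products therefore vanish. Match the rays by Theorem \ref{A}. The $\Q$-vector spaces $\mn_\rho\otimes k$ and $\mn'_\rho\otimes k$ both have dimension $|k|$, so $(*)$ holds.
\end{proof}

\section{Topological rigidity}\label{top}

In this section $G$ and $G'$ are pointed and $f:X\to X'$ is a homeomorphism. Comparing the dimensions of compact subsets gives $\dim H=\dim H'$; call this number $d$.

\subsection{Topological balls}

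\begin{lem}\label{finite}
Let $Y\subset X$ be homeomorphic to a closed $d$-ball, and let $y\in Y\smallsetminus\partial Y$. Then a neighbourhood of $y$ in $Y$ is contained in finitely many sheets.
\end{lem}
\begin{proof}
Choose $v$ in the Lie algebra of $H$ with $\alpha(\exp v)\ge1$ for all weights. Then $\psi_s[x,h]=[x,h\exp(sv)]$ is well defined for $s\ge0$ and jointly continuous. If $\ell_h(x^{-1}x_1)\le s$, then $\psi_s[x,h]$ lies in the sheet of $x_1$. So $\psi_s$ maps a given compact set into finitely many sheets when $s>0$, and into one sheet when $s$ is large. In particular every map from a sphere to $X$ is null-homotopic.

Choose $s>0$ so small that $W=\psi_{[0,s]}(\partial Y)$ misses a neighbourhood $Y_0$ of $y$ in $Y$. Let $F$ be a finite union of sheets containing $\psi_s(Y)$. It is closed. Suppose that $Y_0\not\subset F$. Then $Y$ contains a small open $d$-ball $B$ disjoint from $W\cup F$. Define
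$$q:Y\cup W\cup\psi_s(Y)\longrightarrow S^d$$
by collapsing the complement of $B$ to a point.

The flow defines a map $g$ from the $d$-sphere $\partial(Y\times[0,s])$ to $X$, and $q\circ g$ has degree $\pm1$. But $g$ is null-homotopic in a compact set $Z$ containing its image. Since $\dim Z\le d$, the map $q$ extends to $Z$ \cite[Theorem VI.4]{HW}. So $q\circ g$ is null-homotopic, a contradiction.
\end{proof}

\subsection{Chambers}
We describe the germs of sheets at $o$; translations give the same picture at every point. The \emph{walls} $\ker\rho$ cut $H$ into open \emph{sectors}, which are convex in exponential coordinates. Distinct rays have distinct walls, and there is a sector $C_+$ on which all rays are positive. For a sector $C$, let $U_C\subset P(k)$ be the sum of the weight spaces whose weight is positive on $C$.

By \eqref{meet}, germs of sheets through $o$ are indexed by $P(k)$. A \emph{chamber} $(x,C)$ is the germ of the part of the sheet $x\in P(k)$ lying over $\overline C$. We have $(x,C)=(y,C)$ if and only if $x^{-1}y\in U_C$; otherwise the two are disjoint over $C$. Two chambers meet along a common face. Faces of dimension $d-1$ are called \emph{panels}, and chambers sharing a panel are \emph{adjacent}.

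A panel over $\ker\rho$ belongs to exactly one chamber on the side $\rho>0$, its \emph{upper} chamber, and to infinitely many \emph{lower} chambers. There is a single chamber over $C_+$, the \emph{top} chamber. The \emph{level} of $(x,C)$ is the number of rays negative on $C$; it is the distance to the top chamber in the adjacency graph. The chambers of maximal level are the \emph{bottom} chambers $(x,-C_+)$. They are exactly those which are lower in each of their panels. The germ of the sheet $x$ is the union of the chambers on shortest paths from $(x,-C_+)$ to the top.

\begin{lem}\label{chambers}
For every $z\in X$, the map $f$ sends chambers at $z$ to chambers at $f(z)$, and panels to panels.
\end{lem}
\begin{proof}
By Lemma \ref{finite}, the image of the germ of a sheet is the germ of a $d$-manifold $Y$ contained in a finite union $F$ of chambers. The part of a chamber lying over its open sector is a connected $d$-manifold, open in $F$. Its intersection with $Y$ is closed in it, and open by invariance of domain. So $Y$ contains it or misses it. The rest of $F$ has dimension less than $d$. Hence $Y$ is a union of chambers.

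A chamber $(x,C)$ is the intersection of the sheets $x$ and $xu$, where $u\in U_C$ has a nonzero component in every weight positive on $C$. Its image is thus an intersection of two unions of chambers. Being the closure of a $d$-manifold, it is itself a union of chambers. The same holds for $f^{-1}$, so the image is a single chamber. Panels are the $(d-1)$-dimensional intersections of two chambers.
\end{proof}

\subsection{A point where the top is preserved}
At a given point $f$ need not preserve the top chamber, as one sees for trees. We find points where it does.

\begin{lem}\label{good}
After composing $f$ with translations on both sides, there are a convex open set $\Omega\subset H$, an open embedding $u:\Omega\to H'$ with $f[1,h]=[1,u(h)]$, a bijection $\rho\mapsto\rho'$ between the rays, and continuous strictly increasing functions $g_\rho$ such that
$$\rho'\circ u=g_\rho\circ\rho\quad\text{on }\Omega.$$
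\end{lem}
\begin{proof}
Choose a chamber $c$ at $o$ maximizing the sum of the levels of $c$ and $f(c)$. Suppose that $c$ is the upper chamber of some panel. That panel has a chamber $c_1$ such that both $c_1$ and $f(c_1)$ are lower, and $c_1$ gives a larger sum. So $c$ is a bottom chamber, and by symmetry so is $f(c)$.

After translations we may assume that $f(o)=o'$, $c=(1,-C_+)$ and $f(c)=(1,-C'_+)$. Let $\Omega$ be the intersection of $-C_+$ with a small convex open neighbourhood of $1$. Then $f[1,h]=[1,u(h)]$ for an open embedding $u:\Omega\to-C'_+$, and $u(h)\to1$ as $h\to1$.

Let $y\in\Omega$. By Lemma \ref{chambers}, $u$ induces an isomorphism between the adjacency graphs of the sectors based at $y$ and at $u(y)$. In such a graph, a half-space is the set of vertices closer to one end of a given edge than to the other. So $u$ maps germs of half-spaces at $y$ to germs of half-spaces. In particular it maps the germ of $\{\rho=\rho(y)\}$ onto the germ of a wall $\{\rho'=\rho'(u(y))\}$, and $\rho\mapsto\rho'$ is a bijection.

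We claim that $\rho'$ does not depend on $y$. It is locally constant along the connected set $\Omega\cap\{\rho=s\}$, so it is a function $\rho'_s$ of $s$, and $\rho'_s\circ u$ is constant on that set. If $s_i\to s$ and $\rho'_{s_i}=\sigma'$ for all $i$, then $\sigma'\circ u$ is constant on $\Omega\cap\{\rho=s\}$ by continuity. This forces $\sigma'=\rho'_s$. So $\rho'_s$ is locally constant in $s$, which proves the claim.

Thus $\rho'\circ u=g_\rho\circ\rho$ for a continuous function $g_\rho$ on an interval $(-\varepsilon,0)$. It has no local extremum, so it is strictly monotone. It is negative and tends to $0$ at $0$, so it is increasing.
\end{proof}

\begin{prop}\label{residue}
The bijection $\rho\mapsto\rho'$ is induced by a linear isomorphism between the spans of the weights. If $f$ is bilipschitz, it is induced by a Carnot isomorphism $H\to H'$. Moreover there is a bijection $\Phi:P(k)\to P'(k)$ with $\Phi(1)=1$ and
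$$\Phi(xN_\rho(k))=\Phi(x)N'_{\rho'}(k)\quad\text{for all }x\text{ and }\rho.$$
\end{prop}
\begin{proof}
If $f$ is bilipschitz, so is $u$. Its Pansu differential at a point of differentiability is a Carnot isomorphism. It maps $\{\rho\ge0\}$ into $\{\rho'\ge0\}$, as required.

In general, a linear relation $\sum a_\rho\rho'=0$ gives $\sum a_\rho\,g_\rho\circ\rho=0$ on $\Omega$. Fix $\rho$ with $a_\rho\neq0$. For each $\sigma\neq\rho$, take a finite difference in a direction killed by $\sigma$ but not by $\rho$. This shows that the finite differences of $g_\rho$ of a certain order vanish locally, so $g_\rho$ is a polynomial. Choose $y\in\Omega$ such that all the polynomials arising in this way have positive derivative $\lambda_\rho$ at $\rho(y)$. Put $\lambda_\rho=1$ if $\rho'$ occurs in no relation. Differentiating at $y$, we see that $\rho'\mapsto\lambda_\rho\rho$ respects all linear relations. It thus extends to a linear surjection between the spans. By symmetry their dimensions are equal, so it is an isomorphism.

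Now consider the chambers at $[1,y]$, for some $y\in\Omega$. By Lemma \ref{good}, $f$ sends $(1,C)$ to $(1,C')$, where $C'$ is the sector with the same signs as $C$. In particular it preserves the top chamber. It therefore preserves levels, bottom chambers, and germs of sheets. This defines a bijection $\Phi:P(k)\to P'(k)$ with $\Phi(1)=1$.

Call $x$ \emph{good} if $f(x,C)=(\Phi(x),C')$ for all $C$. Let $x$ be good and $n\in N_\rho(k)$. The sheets $x$ and $xn$ induce two isomorphisms between the graphs of sectors, and these agree on the half-space $\{\rho>0\}$. A half-space is determined by its intersection with $\{\rho>0\}$, and likewise in $H'$. So the two isomorphisms induce the same map on half-spaces, and are equal. Thus $xn$ is good. Since $1$ is good, every $x$ is good.

Finally, $x^{-1}y\in N_\rho(k)$ holds if and only if the sheets $x$ and $y$ share all their chambers over $\{\rho>0\}$. This relation is preserved by $\Phi$ in both directions.
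\end{proof}

\section{From cosets to rings}

\subsection{Maps preserving cosets}
In this subsection opposite rays commute in both groups, and the rays are matched linearly. The groups $P$, $N_\rho$ and the Lie rings are taken over any field of definition of characteristic zero, possibly a different one for $G'$.

\begin{lem}\label{cosets}
Let $\Phi:P\to P'$ be injective, with $\Phi(1)=1$ and $\Phi(xN_\rho)\subset\Phi(x)N'_\rho$ for all $x$ and $\rho$. Then $\Phi$ restricts to an injective additive map $\mj\to\mj'$, and
\begin{equation}\label{bracket}
\Phi([x,y])=[\Phi(x),\Phi(y)]\quad\text{for }x\in\mn_\rho,\ y\in\mn_\sigma,\ \rho\neq\sigma.
\end{equation}
\end{lem}
\begin{proof}
Put $\beta(x,g)=\Phi(x)^{-1}\Phi(xg)$, so that $\beta(x,gg_1)=\beta(x,g)\beta(xg,g_1)$. Let $T_\rho$ be the subgroup generated by the $N_\sigma$ with $\sigma\neq\rho$. Its Lie ring is $\mj+\sum_{\sigma\ne\rho}\mn_\sigma$. So $T_\rho$ is normal, and $J=\bigcap T_\rho$ is the group with Lie ring $\mj$. Clearly $\beta(x,T_\rho)\subset T'_\rho$, and hence $\beta(x,J)\subset J'$.

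We first show that
\begin{equation}\label{depend}
\text{for }n\in N_\rho,\ \beta(x,n)\text{ depends only on }xT_\rho.
\end{equation}
Let $m\in N_\sigma$ with $\sigma\neq\rho$. Let $V$ be generated by $N_\sigma$ and the groups of the rays strictly between $\rho$ and $\sigma$; if $\sigma=-\rho$, take $V=N_\sigma$. Then $N_\rho$ normalizes $V$ and meets it trivially, and likewise in $P'$. Writing $mn=nm_1$ with $m_1\in V$, we get
$$\beta(x,m)\beta(xm,n)=\beta(x,n)\beta(xn,m_1).$$
Projecting from $V'\rtimes N'_\rho$ to $N'_\rho$ gives $\beta(xm,n)=\beta(x,n)$. This proves \eqref{depend}.

Let $g\in T_\rho$, written as a word in the $N_\sigma$ with $\sigma\ne\rho$. Since $N_\rho\subset T_\sigma$ for each such $\sigma$, \eqref{depend} gives $\beta(xn,g)=\beta(x,g)$ for $n\in N_\rho$. For $g\in J$ this holds for every $\rho$, so $\beta(x,g)$ is independent of $x$. Thus $\Phi|_J$ is a homomorphism $J\to J'$. By the Malcev correspondence it is a homomorphism of Lie rings. Let $\Delta\subset P\times P'$ be its graph.

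For $n\in N_\rho$, $m\in N_\sigma$ and $g\in J$, the cocycle identity and \eqref{depend} give
\begin{align*}
\Phi(ngn^{-1})&=\Phi(n)\Phi(g)\Phi(n)^{-1},\\
\Phi(nmn^{-1}m^{-1})&=\Phi(n)\Phi(m)\Phi(n)^{-1}\Phi(m)^{-1}.
\end{align*}
So $(n,\Phi(n))$ and $(m,\Phi(m))$ normalize $\Delta$ and commute modulo $\Delta$. By the Malcev correspondence again, their Lie bracket lies in $\Delta$. This is \eqref{bracket}.
\end{proof}

\subsection{The pointed case}

\begin{proof}[Proof of necessity in Theorem \ref{C} and in Theorem \ref{B}{\rm(a)}]
In the latter case, $G'$ is pointed by Theorem \ref{A}. By Proposition \ref{residue}, it remains to construct an isomorphism of cross rings. We work over $k$.

Apply Lemma \ref{cosets} to $\Phi$ and its inverse. Then $\Phi$ maps $\mn_\rho$ onto $\mn'_\rho$, and is an additive bijection from $\mj$ to $\mj'$. By \eqref{bracket}, it maps $\mc_\rho$ onto $\mc'_\rho$. Also by \eqref{bracket}, for $x_1,x_2\in\mn_\rho$ the element $\Phi(x_1+x_2)-\Phi(x_1)-\Phi(x_2)$ commutes with every other ray, so it lies in $\mc'_\rho$. Hence $\Phi$ induces an additive bijection $\theta:\mn_\rho/\mc_\rho\to\mn'_\rho/\mc'_\rho$.

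Choose decompositions $\mc_\rho=(\mc_\rho\cap\mj_\rho)\oplus D_\rho$ and $\mn_\rho=\mj_\rho\oplus D_\rho\oplus W_\rho$, and similarly $D'_\rho$. We have $D_\rho=0$ if and only if $D'_\rho=0$. Otherwise both have dimension $|k|$ over $\Q$. Define a $\Q$-linear map $\mn_\rho\to\mn'_\rho$ to be $\Phi$ on $\mj_\rho$, any isomorphism onto $D'_\rho$ on $D_\rho$, and any lift of $\theta$ on $W_\rho$. It is bijective, lifts $\theta$, and extends $\Phi|_{\mj_\rho}$. By \eqref{bracket}, the sum of these maps is an isomorphism of cross rings.
\end{proof}

\subsection{The thin case}\label{thin}

\begin{proof}[Proof of Theorem \ref{B}, necessity in case {\rm(c)}]
Choose basis vectors $e_\rho\in\mn_\rho$ and $e'_\rho\in\mn'_\rho$. Let $F\subset\R$ be a countable real closed field containing the structure constants of $\mr$. Apply Proposition \ref{blow} to the group $\Gamma$ of $F$-points. By \eqref{equiv} and \eqref{step}, Lemma \ref{cosets} applies. Write $\Phi(xe_\rho)=\phi_\rho(x)e'_\rho$ and $t_\rho=\phi_\rho(1)\neq0$.

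Suppose that $[e_\rho,e_\sigma]=be_\tau$ with $b\ne0$. By \eqref{bracket}, $[e'_\rho,e'_\sigma]=b'e'_\tau$ with $b'\neq0$, and
$$\phi_\tau(bxy)=b'\phi_\rho(x)\phi_\sigma(y)\qquad(x,y\in F).$$
By symmetry the two algebras have the same number of nonzero brackets, so these are all those of $\mr'$. Since $\phi_\tau$ is additive, the identity shows that $\varsigma=\phi_\rho/t_\rho=\phi_\sigma/t_\sigma$ is a field embedding $F\to K_1$, and that $\phi_\tau=t_\tau\varsigma$. Therefore
\begin{equation}\label{mono}
\varsigma(b)/b'=t_\rho t_\sigma/t_\tau.
\end{equation}
Link the three rays of each nonzero bracket. Then $\varsigma$ is constant on each connected class of rays, and we treat the classes separately.

It suffices to solve the system $b/b'=s_\rho s_\sigma/s_\tau$ in $\R^\times$, for then $e_\rho\mapsto s_\rho e'_\rho$ is an isomorphism. As $F$ is real closed, $\varsigma$ preserves the order. So the signs of the $t_\rho$ solve the equations for the signs. For the absolute values we have a linear system in the logarithms. It is solvable provided that $\prod(b/b')^m=1$ for every family of integers $m$ for which the product of the monomials $(s_\rho s_\sigma/s_\tau)^m$ is trivial. For such a family, \eqref{mono} shows that $\varsigma(\prod b^m)=\prod b'^m$. An order-preserving embedding cannot move a real number to a different real number, so $\prod b^m=\prod b'^m$.
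\end{proof}

\section{Construction of equivalences}

We now prove sufficiency in Theorems \ref{B} and \ref{C}. In the first case, let $\varphi:H\to H'$ be the given Carnot isomorphism. In the second, let $\varphi$ be a homeomorphism, linear in exponential coordinates, which induces the given isomorphism on the spans of the weights. We use $\varphi$ to view the weights of $G'$ as functions on $H$. Let $\psi$ be the given isomorphism of cross rings.

\subsection{Extension to the valued field}
The subscript $K$ is omitted from $\mc$ and $\mc'$ when they appear in cosets. Subspaces and quotients of $(\mn_\rho)_K$ inherit the filtration by the $N_\rho^s$.

\begin{lem}\label{hahn}
There are additive bijections $\Theta:(\mr/\mc)_K\to(\mr'/\mc')_K$ and $\Xi:\mj_K\to\mj'_K$, preserving the rays and their filtrations in both directions, such that
$$\Xi(x\times y)=\Theta x\times\Theta y\quad\text{and}\quad\Theta(z+\mc)=\Xi z+\mc'\ \ (z\in\mj_K).$$
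Moreover $\mc_\rho\subset\mj$ if and only if $\mc'_\rho\subset\mj'$.
\end{lem}
\begin{proof}
The map $\psi$ preserves the annihilator and the additive span of the products. This gives the last assertion. It also identifies $A=(\mr/\mc)\otimes k$ and $B=\mj\otimes k$ with their analogues for $G'$. Each of $A$ and $B$ thus has two gradings by weights, both refining the decomposition into rays. Say that an element has \emph{ratio} $\lambda>0$ if it is a sum of elements homogeneous for both gradings, with weights $\alpha$ and $\lambda\alpha$.

Let $x,y\in A$ have non-proportional first weights $\alpha,\gamma$. Write $x=\sum x^\lambda$ and $y=\sum y^\mu$, where $x^\lambda$ has second weight $\lambda\alpha$ and $y^\mu$ has second weight $\mu\gamma$. The elements $x^\lambda\times y^\mu$ have distinct second weights, and their sum lies in the ray of $\alpha+\gamma$. So they vanish for $\lambda\ne\mu$, and $x^\lambda\times y$ lies in the ray of $\alpha+\gamma$. It follows that a component of $x^\lambda$ of first weight $\nu\alpha$, with $\nu\neq1$, annihilates $y$. As $y$ is arbitrary, this component is zero.

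Hence $A$ is the direct sum of its finitely many subgroups $A^\lambda$ of ratio $\lambda$, and $A^\lambda\times A^\mu=0$ for $\lambda\ne\mu$. Similarly $B=\bigoplus B^\lambda$, where $B^\lambda$ is spanned by $A^\lambda\times A^\lambda$. The natural map $B\to A$ preserves ratios.

Elements of $(\mr/\mc)_K$ and $\mj_K$ are Hahn series with coefficients in $A$ and $B$. On series whose coefficients have ratio $\lambda$, define $\Theta$ and $\Xi$ by
$$\sum x_sT^s\longmapsto\sum\psi(x_s)T^{\lambda s}.$$
The two identities hold because different ratios do not interact. On the part of first weight $\alpha$ and ratio $\lambda$, the norm is raised to the power $\lambda$ while the weight is multiplied by $\lambda$. So the filtrations are preserved.
\end{proof}

\subsection{Ultrametric sections}
A \emph{filtered group} is a group $E$ with an increasing family of subgroups $(E^s)_{s\in\R}$, with union $E$ and trivial intersection, such that $E^s=\bigcap_{s'>s}E^{s'}$. Put $E^{<s}=\bigcup_{s'<s}E^{s'}$. The cosets $yE^s$ and $yE^{<s}$ are the closed and open balls of radius $e^s$ for a left-invariant ultrametric.

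These axioms, and spherical completeness, pass to extensions that are exact at each level $s$. By induction on the dimension, they hold for the subquotients of $N_\rho$ given by real graded subalgebras.

\begin{lem}\label{digits}
Let $q_i:E\to M_i$ $(i=1,2)$ be homomorphisms of filtered groups with $q_i(E^s)=M_i^s$, where $E$ is spherically complete. Suppose that for each $s$ there is a subset $S_s\subset E^s/E^{<s}$, containing the trivial coset, which each $q_i$ maps bijectively onto $M_i^s/M_i^{<s}$. Then there is a subset $S\subset E$ which each $q_i$ maps isometrically onto $M_i$.
\end{lem}
\begin{proof}
Well-order $E$. The \emph{digit} of $y$ at level $s$ is $b^{-1}yE^{<s}$, where $b$ is the least element of $yE^s$. Let $S$ be the set of elements whose digit at every level $s$ is in $S_s$. Two points of $S$ at distance $e^s$ have different digits at level $s$, so their images are at distance $e^s$.

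Given $m\in M_i$, we construct points $y_\xi\in S$ by transfinite induction, starting with the least element $y_0$ of $E$. Suppose that $q_i(y_\xi)$ is at distance $e^{s_\xi}$ from $m$. In $y_\xi E^{s_\xi}$, choose the open ball of the same radius whose digit is in $S_{s_\xi}$ and whose image contains $m$. Let $y_{\xi+1}$ be its least element. At a limit stage, take the least element of the intersection of the balls chosen so far, which is nonempty.

Each new point is in $S$. Indeed, each of its digits is either the one just chosen, or a digit of an earlier point, or trivial by minimality. The real numbers $s_\xi$ strictly decrease, so the process stops, and then $q_i(y_\xi)=m$.
\end{proof}

\subsection{The equivalence}
Consider the additive subgroups
$$\me=\{(x,x')\in\mr_K\times\mr'_K:\ \Theta(x+\mc)=x'+\mc'\}=\bigoplus\me_\rho,\qquad\Delta=\text{graph}(\Xi)\subset\me.$$
For $\rho\ne\sigma$ we have $[\me_\rho,\me_\sigma]\subset\Delta$, and these brackets span $\Delta$. The computation of \S\ref{cross} shows that $[\me,\Delta]\subset\Delta$.

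We check that $\me$ is a Lie subring. Let $u,v\in\me_\rho$, and choose $w\in\me_\rho$ with $[u,v]-w=(0,z')$. By the Jacobi identity, the bracket of $(0,z')$ with any element of $\me_\sigma$, $\sigma\ne\rho$, lies in $\Delta$. Its first coordinate is zero, so it vanishes. Hence $z'\in\mc'_K$, and $[u,v]\in\me$.

Thus $\me/\Delta$ is the direct product of the groups $E_\rho=\me_\rho/(\me_\rho\cap\Delta)$. Let $E_\rho^s$ be the image of $\me_\rho\cap(N_\rho^s\times N_\rho'^s)$. Put $M_\rho=(\mn_\rho/\mj_\rho)_K$ and $M'_\rho=(\mn'_\rho/\mj'_\rho)_K$. By Lemma \ref{hahn}, the two projections give exact sequences
$$1\to(\mc'_\rho)_K^s\to E_\rho^s\to M_\rho^s\to1,\qquad1\to(\mc_\rho)_K^s\to E_\rho^s\to M_\rho'^s\to1.$$
In particular $E_\rho$ is a spherically complete filtered group.

The set $E_\rho^s/E_\rho^{<s}$ is a $\Q$-vector space. It maps linearly onto $M_\rho^s/M_\rho^{<s}$ and onto $M_\rho'^s/M_\rho'^{<s}$; let $V_1$ and $V_2$ be the kernels. By the exact sequences,
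$$V_1/(V_1\cap V_2)\cong(\mc'_\rho/\mc'_\rho\cap\mj')\otimes k,\qquad V_2/(V_1\cap V_2)\cong(\mc_\rho/\mc_\rho\cap\mj)\otimes k.$$
These have the same dimension over $\Q$, by the last assertion of Lemma \ref{hahn}. So $V_1$ and $V_2$ have a common complement. Lemma \ref{digits} now gives $S_\rho\subset E_\rho$ projecting isometrically onto both $M_\rho$ and $M'_\rho$.

\begin{proof}[Proof of sufficiency in Theorems \ref{B} and \ref{C}]
The preimage of $\prod S_\rho$ in the group $\me$ is the graph of a bijection $\Phi:P\to P'$. Indeed, $\prod S_\rho$ projects bijectively onto $P/\mj_K$ and $P'/\mj'_K$, and $\Delta$ projects bijectively onto $\mj_K$ and $\mj'_K$.

Suppose that $x^{-1}y\in P_h$. The image of $(x^{-1}y,\Phi(x)^{-1}\Phi(y))$ in $E_\rho$ lies in $E_\rho^{\rho(h)}$, since the projection of $S_\rho$ to $M_\rho$ is isometric. So this pair equals $(e,e')(z,\Xi z)$ with $e\in P_h$, $e'\in P'_{\varphi(h)}$ and $z\in\mj_K$. Then $z\in P_h$, whence $\Xi z\in P'_{\varphi(h)}$. By symmetry, \eqref{equiv} holds for all $x,y\in P$. Therefore
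$$F[x,h]=[\Phi(x),\varphi(h)]$$
is a well-defined bijection $X\to X'$.

Let $\ell_h(x^{-1}y)=s$. By induction along the lower central series, $x^{-1}y$ is a product of a bounded number of elements $n\in\bigcup N_\rho$ with $\ell_h(n)=O(s)$. Each such $n$ lies in some $P_{h_1}$, where all weights of $G$ and $G'$ differ by $O(s)$ at $h$ and $h_1$. By \eqref{equiv} and \eqref{ultra}, we get $\ell'_{\varphi(h)}(\Phi(x)^{-1}\Phi(y))=O(s)$. The reverse estimate is symmetric. By \eqref{dist}, $F$ is a homeomorphism, and it is bilipschitz when $\varphi$ is.
\end{proof}

\section{Illustration}

\begin{ex}
Let $\R$ act on the Heisenberg group with weights $1,-1,0$. The semidirect product and $\mathrm{SOL}$ have one-dimensional cones and the same rays. By Theorem \ref{B}(b), their cones are not bilipschitz homeomorphic.

Let $\R^2$ act on the Heisenberg group and on $\R^3$ with weights $\alpha,\gamma,\alpha+\gamma$, where $\alpha$ and $\gamma$ are independent. Both cones are contractible and two-dimensional. By Theorem \ref{C}, they are not homeomorphic.
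\end{ex}

\begin{ex}\label{cr}
Let $F$ be $\R$ or $\C$, and let $\lambda\in F\smallsetminus\{0,1\}$. Consider the linear forms $l_1,\dots,l_4$ on $F^2$ given by $x_1$, $x_2$, $x_1+x_2$, $x_1+\lambda x_2$. Let $H=\R^5$, with dual basis $\alpha,\gamma_1,\dots,\gamma_4$. Define a pointed model $G_\lambda$ by
$$\mr=F^2\oplus\bigoplus_{i=1}^4(Fe_i\oplus Ff_i),\qquad[x,e_i]=l_i(x)f_i,$$
where $F^2$, $e_i$, $f_i$ have weights $\alpha$, $\gamma_i$, $\alpha+\gamma_i$.

A linear symmetry of the rays fixes the ray of $\alpha$ and permutes the indices. As in \S\ref{thin}, an isomorphism of cross rings is semilinear on $F^2\otimes k$, for an automorphism $\varsigma$ of the field $F\otimes k$, and it permutes the four lines $\ker l_i$. So the cones of $G_\lambda$ and $G_{\lambda'}$ are homeomorphic if and only if some $\varsigma$ maps $\lambda$ to one of the six cross-ratios associated with $\lambda'$. In that case they are bilipschitz homeomorphic.

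If $F=\R$, then $\varsigma$ preserves the order, so $\lambda$ is itself one of these six numbers. We obtain continuum many homeomorphism types of cones. If $F=\C$, then $F\otimes k$ is algebraically closed. All transcendental values of $\lambda$ then give the same cone, although they give continuum many non-isomorphic groups.
\end{ex}

\end{document}
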